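# The Sharp Threshold for a Random Permutation to Contain Every Pattern

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that there is a constant $c_*$ such that a random permutation of length $ck^2$ contains all patterns of length $k$ with probability tending to one if $c>c_*$, and with probability tending to zero if $c<c_*$. The constant is given by a variational formula over Ulam–Hammersley problems. In particular, it takes asymptotically no longer to see all $k!$ patterns than to see the hardest one, and nearly hardest patterns can be made by repeating one fixed pattern along the diagonal. The main tool is a concentration inequality that comes from the first step analysis of sequential selection.

## 1. Monotone Subsequences and Universal Permutations

Let $S_k$ be the set of permutations of $[k]=\{1,\dots,k\}$, and let $\sigma_n$ be uniformly distributed on $S_n$. A sequence *contains* the pattern $\pi\in S_k$ if it has a subsequence of $k$ distinct terms in the same relative order as $\pi(1),\dots,\pi(k)$. It is *$k$-universal* if it contains every $\pi \in S_k$.

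Ulam's problem concerns the increasing pattern. By Logan and Shepp (1977) and Vershik and Kerov (1977), the longest increasing subsequence of $\sigma_n$ has length $(2+o(1))\sqrt n$. An observer who must select terms as they arrive can get $(\sqrt2+o(1))\sqrt{n}$ of them (Samuels and Steele, 1981), and Peng and Steele (2016) refined the optimal mean to $\sqrt{2n}+\frac16\log n+O(1)$.

Our subject is Ulam's problem for all patterns at once, that is, the behavior of
$$U_n=\max\{k:\ \sigma_n \text{ is } k\text{-universal}\}.$$
Alon conjectured that universality has a sharp threshold at $n=k^2/4$; see Arratia (1999). He and Kwan (2020) proved that $n=2000k^2\log\log k$ suffices, and Altschuler, Dubroff and Tikhomirov (2026) report this as the best available bound. We show that a sharp threshold exists, and we identify what determines it.

For a pattern $\rho$, let $\rho^{\oplus N}$ consist of $N$ copies of $\rho$, each above and to the right of the one before. Let $L_n(\rho)$ be the greatest length of a pattern $\rho^{\oplus N}$ contained in $\sigma_n$. The superadditivity argument of Hammersley (1972) and Kingman (1973) applies without change and gives a constant $\gamma(\rho)$ such that
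$$L_n(\rho)/\sqrt n\to\gamma(\rho)\quad\text{in probability.}$$
The same limit holds for a Poisson sample of mean size $n$.

Counting subsequences gives $\gamma(\rho)\le e$. We also have $\gamma(\rho)\ge1$, since any pattern of length $k$ can be selected from $(1+o(1))k^2$ independent uniform variables by reserving an interval of length $1/k$ for each value. The one-point pattern has $\gamma(1)=2$. Set
$$\gamma_*=\inf_\rho\gamma(\rho),\qquad c_*=\gamma_*^{-2}\in[1/4,\,1].$$

**Theorem 1 (Sharp Threshold for Universality).** *As $n\to\infty$, $U_n/\sqrt n\to\gamma_*$ in probability. Equivalently,*
$$\lim_{k\to\infty}P\big(\sigma_{\lfloor ck^2\rfloor}\text{ is $k$-universal}\big)=\begin{cases}1,&c>c_*,\\0,&c<c_*.\end{cases}$$

The case $c<c_*$ is immediate. Choose $\rho$ with $\gamma(\rho)\sqrt c<1$. Then with high probability the longest pattern $\rho^{\oplus N}$ of length at most $k$ is missing, and so is each of its extensions to length $k$. The content of the theorem is that these nearly monotone patterns are, to first order, the only obstruction.

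The proof passes through random words. Let $\mathcal P_k(C,c)$ be the set of $\pi\in S_k$ with the following property: with probability at least $1/2$, a uniform word of length $\lfloor ck^2\rfloor$ over $[Ck]$ contains a copy of $\pi$ that avoids the $k$ largest letters.

**Theorem 2 (Individual Containment vs Simultaneous Containment).** *Fix an integer $C\ge2$ and numbers $c'>c>0$. With probability tending to one, a uniform word of length $\lfloor c'k^2\rfloor$ over $[Ck]$ contains every member of $\mathcal P_k(C,c)$.*

Section 2 gives the concentration inequality that is used throughout. Section 3 reduces Theorem 1 to Theorem 2 by showing that an alphabet of linear size is almost as good as a continuous one. Sections 4 and 5 prove Theorem 2. Section 6 records some consequences and two open problems.

## 2. Waiting Times for Subwords

For words over $[R]$, write $x\preceq y$ if $x$ is a subsequence of $y$. A set $\mathcal L$ of words is *upward closed* if $x\in\mathcal L$ and $x\preceq y$ imply $y\in\mathcal L$. Let $\Xi_n$ be the first $n$ letters of an infinite uniform word.

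**Lemma 3 (Concentration).** *For every upward closed $\mathcal L$ and all integers $n\ge0$ and $u\ge1$,*
$$P(\Xi_n\in\mathcal L)\,P(\Xi_{n+u}\notin\mathcal L)\le\exp\Big(-\frac{u^2}{8R(n+u)}\Big).$$

The proof uses a value function martingale of the kind found in Arlotto, Nguyen and Steele (2015) and in Altschuler et al. (2026). Here the state is the whole past, so nothing has to be selected irrevocably.

*Proof.* Assume $\mathcal L\neq\emptyset$, and let $T=\min\{j:\Xi_j\in\mathcal L\}$. Let $V(x)<\infty$ be the expected number of uniform letters that must be appended to $x$ to reach $\mathcal L$. First step analysis gives
$$V(x)=1+\frac1R\sum_{a=1}^RV(xa)\qquad(x\notin\mathcal L),$$
and upward closure gives $V(xa)\le V(x)$. So the $R$ numbers $V(x)-V(xa)$ are nonnegative and have sum $R$.

Put $\Delta_j=V(\Xi_{j-1})-V(\Xi_j)$ for $j\le T$, and $\Delta_j=1$ for $j>T$. Then $0\le\Delta_j\le R$, and $\Delta_j$ has conditional mean one. By convexity, for $0\le\theta\le1$,
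$$E\big[e^{\pm\theta\Delta_j/R}\mid\Xi_{j-1}\big]\le e^{(\pm\theta+\theta^2)/R}.$$
If $T\le n$, then $\sum_{j\le n}\Delta_j\ge ET$. If $T>n+u$, then $\sum_{j\le n+u}\Delta_j\le ET$. When the two exponential Markov bounds are multiplied, $ET$ cancels and leaves $\exp\{(-\theta u+\theta^2(2n+u))/R\}$. Take $\theta=u/(4n+2u)$. ∎

## 3. Reduction to an Alphabet of Linear Size

**Proposition 4.** *For each $c>c_*$ there is an integer $C\geq 2$ such that $\mathcal P_k(C,c)=S_k$ for all large $k$.*

This and Theorem 2 imply Theorem 1. Indeed, if $X_1,\dots,X_n$ are independent and uniform on $[0,1]$, then their relative order has the law of $\sigma_n$, and they contain every pattern contained in the word $(\lceil CkX_j\rceil)_{j\le n}$.

To prove the proposition we must find copies of $\pi$ whose values are all well separated. We work with planar Poisson processes, whose points are read from left to right. Let $p(\pi,a)$ be the probability that a process of unit intensity contains $\pi$ in an axis-parallel rectangle of area $a$.

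**First Step: A Bound for Each Pattern**

The next lemma uses coarse graining in the manner of Alexander (1994).

**Lemma 5.** *For each $c>c_*$ there is an $A$ such that $p(\pi,ck^2)\ge k^{-A}$ for all large $k$ and all $\pi\in S_k$.*

*Proof.* Fix $a$ with $\sqrt{c_*}<a<\sqrt c$, and put $s=\lceil aNk\rceil$. Since $a\gamma(\pi)>1$, the square $[0,s]^2$ contains $\pi^{\oplus N}$ with probability tending to one as $N\to\infty$.

On this event there are integers $0=x_0\le\dots\le x_N\le s$ and $0=y_0\le\dots\le y_N\le s$ such that the $j$th copy of $\pi$ lies in $[x_{j-1},x_j+1]\times[y_{j-1},y_j+1]$. For large $k$ there are at most $\binom{s+N}{N}^2\le k^{3N}$ choices of these integers.

The widths and heights of the rectangles add up to at most $2(s+N)$. A rectangle of area greater than $ck^2$ has width plus height greater than $2\sqrt c\,k$. Hence, for large $k$, at least $\alpha N$ of the rectangles have area at most $ck^2$, where $\alpha=(1-a/\sqrt c)/2$.

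The copies use disjoint sets of points. By the BK inequality for Poisson processes (van den Berg, 1996), the probability that increasing events occur disjointly is at most the product of their probabilities. Thus $1-o(1)\le\big(k^3p(\pi,ck^2)^\alpha\big)^N$. Let $N\to\infty$ and take $A=3/\alpha$. ∎

**Second Step: Tubes for Increasing Sequences**

The obvious way to locate an increasing sequence in $[0,s]^2$ to accuracy $W$ takes order $s/W$ bits. We need an arbitrarily small multiple of this. The saving comes from the familiar fact that a Lipschitz function is nearly linear at most scales.

**Lemma 6.** *For each $\delta>0$ there is a finite set $\mathcal W$ of positive integers with the following property. For all large $s$ there are families $\mathcal G_W$, $W\in\mathcal W$, each consisting of at most $e^{\delta s/W}$ sets of area at most $12Ws$, such that every finite increasing sequence of points in $[0,s]^2$ lies in a member of one of the families.*

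*Proof.* Take an integer $M\ge2$ with $6\log(3M)\le\delta M$, and let $\mathcal W=\{M^j:0\le j<M^2\}$. Let $S\in[2s,3s]$ be a multiple of $M^{M^2}$.

An increasing sequence lies on a curve $y-x=\varphi(x+y)$, where $\varphi$ is $1$-Lipschitz on $[0,S]$ and $\varphi(0)=0$. Let $\varphi_W$ interpolate $\varphi$ linearly between the multiples of $W$. The $M^2$ functions $\varphi_W'-\varphi_{MW}'$, $W \in \mathcal W$, are orthogonal in $L^2[0,S]$, and their squared norms have sum at most $S$. By Cauchy–Schwarz, some $W\in\mathcal W$ therefore satisfies
$$\int_0^S|\varphi_W'-\varphi_{MW}'|\le S/M.$$

Divide $[0,S]$ into intervals $I$ of length $MW$, and set $e_I=\lceil W^{-1}\int_I|\varphi_W'-\varphi_{MW}'|\rceil$. Then $e_I\le2M$ and $\sum_Ie_I\le2S/(MW)$. Let $\psi$ interpolate $W\lfloor\varphi/W\rfloor$ linearly between the multiples of $MW$. On each $I$ we have
$$|\varphi-\psi|\le(2+e_I)W.$$
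These inequalities define a tube whose area in the $(x,y)$ plane is $\sum_IMW^2(2+e_I)\le4WS\le12Ws$. On each $I$ there are at most $(2M+1)^2$ choices for $e_I$ and the increment of $\psi$. So there are at most $(3M)^{2S/(MW)}\le e^{\delta s/W}$ tubes. ∎

**Third Step: Passing a Gap to Its Neighbor**

Fix a rectangle with its base at height zero. In a copy of $\pi$, let $y_v$ be the height of the point that represents the value $v$, and put $y_0=0$. For a nonnegative vector $\mathbf g$, let $P_\mu(\mathbf g)$ be the probability that a process of intensity $\mu$ contains a copy with $y_v-y_{v-1}>g_v$ for all $v\in[k]$.

**Lemma 7.** *Let $g>0$ and $0<\tau\le1$. Suppose that $K\subset[k-1]$ has no two consecutive elements, and that $(g_v,g_{v+1})=(g,0)$ for all $v\in K$. Form $\mathbf g'$ by changing each of these pairs to $(g/2,\tau g/4)$. Then $P_{(1+\tau)\mu}(\mathbf g')\ge P_\mu(\mathbf g)$.*

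*Proof.* Cut the rectangle into equal vertical strips, and count only copies with at most one point in each strip. It suffices to prove the inequality for such copies and then let the number of strips grow.

We convert the strips one at a time, as in the comparison method of McDiarmid (1981). A converted strip has intensity $(1+\tau)\mu$. For $v\in K$, the two gaps next to $y_v$ must obey the new bounds if the point for $v$ is in a converted strip, and the old bounds otherwise. All other gaps keep their bounds.

Consider one conversion, and condition on the points outside the strip. If these already contain a valid copy, nothing changes. Otherwise, consider each valid placement of all values but one, say $v$, that leaves the horizontal position of $v$ available in the strip. It gives an interval $I$ of acceptable heights before the conversion and an interval $J$ after it. If $v\notin K$, then $I=J$. If $v\in K$, then
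$$I=(y_{v-1}+g,\ y_{v+1}),\qquad J=(y_{v-1}+g/2,\ y_{v+1}-\tau g/4).$$
When this $I$ is nonempty, $|J|\ge g/4$. So in every case $I$ is covered by $J$ extended upward by $\tau|J|$.

Extending each component of $\bigcup J$ upward by $\tau$ times its length therefore covers $\bigcup I$, and $|\bigcup I|\le(1+\tau)|\bigcup J|$. The extra intensity pays for this factor, so the chance that the strip supplies an acceptable point does not decrease. ∎

**Completion of Proof of Proposition 4**

Choose $c_1>c_*$ and an integer $b\ge2$ so that, with $\varepsilon=1/b$, we have $e^{8\varepsilon}c_1<c$. A number $\delta\in(0,1]$ will be chosen later in terms of $c_1$ and $b$ only.

Given $\pi\in S_k$, form $\pi^+$ by appending an increasing sequence of $\lceil k/b\rceil$ *markers*, with one marker just below each value $v\equiv1\pmod b$. Put $s=\sqrt{c_1}\,(k+\lceil k/b\rceil)$. By Lemmas 5 and 6, for large $k$ there are $W\in\mathcal W$ and $\Gamma\in\mathcal G_W$ such that
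$$P\big([0,s]^2\text{ contains }\pi^+\text{ with all its markers in }\Gamma\big)\ge2e^{-2\delta s/W}.$$
The probability that $\Gamma$ holds more than $24Ws$ points is at most $e^{-4Ws}\le e^{-2\delta s/W}$.

Scan the square upward. Immediately above each point in $\Gamma$, insert a horizontal strip of height $h=\varepsilon/(24W)$ that carries an independent Poisson process. Continue with an independent process above the top. By the strong Markov property, the result is a Poisson process of unit intensity on $[0,s]\times[0,\infty)$. The insertions preserve the order of the old points. So, with probability at least $e^{-2\delta s/W}$, the rectangle $[0,s]\times[0,(1+\varepsilon)s]$ contains a copy of $\pi$ with
$$y_v-y_{v-1}>h\quad\text{for all }v\equiv1\pmod b.$$

Now apply Lemma 7 successively for $r=1,\dots,b-1$, with $\tau=\varepsilon^2$ and $K=\{v<k:v\equiv r \bmod b\}$. We find that, at intensity $e^\varepsilon$, there is with probability at least $e^{-2\delta s/W}$ a copy in which *every* gap exceeds $\kappa/W$, where $\kappa=(\varepsilon/48)(\tau/4)^{b-1}$.

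Choose an integer $C_0=C_0(c_1,b)$ with $(1+\varepsilon)s\le C_0\kappa k$, and cut the rectangle into $R=C_0Wk$ equal rows. The points of such a copy lie in distinct rows. Except with probability $e^{-\Omega(k^2)}$, the rectangle holds at most $n=\lfloor e^{5\varepsilon}c_1k^2\rfloor$ points. Hence, for words over $[R]$,
$$P(\Xi_n\text{ contains }\pi)\ge\tfrac12e^{-2\delta s/W}.$$
Lemma 3, with $u=\lceil\varepsilon n\rceil$, now gives
$$P(\Xi_{n+u}\text{ does not contain }\pi)\le2\exp\{(2\delta s-ak)/W\},$$
where $a>0$ depends only on $c_1$ and $b$. Choose $\delta$ so that $2\delta s\le ak/2$. Since $\mathcal W$ is finite, the bound tends to zero uniformly in $\pi$.

Finally, let $C-1\ge b$ be a common multiple of the numbers $C_0W$, $W \in \mathcal W$. Subdividing the letters equally can only help, so the same conclusion holds over $[(C-1)k]$. With high probability, a uniform word of length $\lfloor ck^2\rfloor$ over $[Ck]$ has at least $n+u$ letters in $[(C-1)k]$. ∎

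## 4. Blocks, Bands, and Tests

For the rest of the proof, fix $C,c,c'$ as in Theorem 2, and put
$$\varepsilon=(c'-c)/8,\qquad R=Ck,\qquad\lambda=\lceil\log^2k\rceil,\qquad D=\lceil e^{\sqrt{\log k}}\rceil.$$
Thus $D$ eventually exceeds every fixed power of $\lambda$. Let $\mathcal Q$ be the set of numbers $\lceil k^{0.7}\rceil D^{3j}$, $j\ge0$, that do not exceed $k^{0.9}$. The *host* $\xi$ is a uniform word of length $\lfloor c'k^2\rfloor$ over $[R]$. All estimates are for large $k$ and are uniform in $\pi$.

A *frame* for $\pi$, with parameter $B$, consists of the following.

1. A number $Q\in\mathcal Q$ and a division of the sequence $\pi(1),\dots,\pi(k)$ into $m$ consecutive *blocks* of at most $Q$ values each, where $k/Q\le m\le2k/Q$.
2. A division of the values $[k]$ into intervals of size at most $B$, called *groups*. If distinct blocks $i$ and $j$ meet the same group, then $|i-j|\ge D$.
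3. For each group, an interval of at most $B^2$ letters in $[R-k]$, called its *band*. The bands are disjoint and ordered like the groups. We write $I_v$ for the band of the group of $v$.
4. Nonnegative integers $w_1,\dots,w_m\le\lambda RQ$ with sum at most $(c+\varepsilon)k^2$.

Let $\mathcal Z$ be the set of strictly increasing maps $z:[k]\to[R-k]$ with $z(v)\in I_v$ for all $v$. Such a map can be chosen separately on each group. Let $z^i$ be the word obtained by applying $z$ to block $i$. For $Z\subset\mathcal Z$, define
$$\Phi_i(Z)=P\big(\text{some }z\in Z\text{ has }z^j\preceq\Omega_j\text{ for all }j>i\big),$$
where the $\Omega_j$ are independent uniform words of lengths $w_j$.

**Lemma 8.** *There is a constant $B$ such that every $\pi\in\mathcal P_k(C,c)$ has a frame with $\Phi_0(\mathcal Z)\ge k^{-3m}$.*

*Proof.* Divide $[k]$ into *runs* of $B$ consecutive values, the last possibly shorter. At most $Bk$ pairs of values share a run.

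The intervals $[Q/D,2DQ]$, $Q\in\mathcal Q$, are disjoint, and $|\mathcal Q|\to\infty$. So for some $Q$, only $o(k)$ of these pairs have positions in $\pi$ whose distance lies in $[Q/D,2DQ]$. A randomly shifted grid of spacing $Q$ separates two positions at distance less than $Q/D$ with probability at most $1/D$. We can therefore choose blocks as in (1) so that all but $o(k)$ runs satisfy the separation condition in (2).

Given a copy of $\pi$ with letters in $[R-k]$, call a run *exceptional* if it violates that condition or if its extreme letters differ by at least $B^2$. There are at most $R/B^2+o(k)$ exceptional runs. Record the letters of the extreme values of every run, and the letters of all values in exceptional runs. At most $(C+3)k/B$ values are recorded. A record is determined by its set of values and its set of letters, so there are at most $e^{\eta k}$ records, where $\eta\to0$ as $B\to\infty$.

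Some fixed record therefore occurs in $\Xi_{\lfloor ck^2\rfloor}$ with probability at least $\frac12e^{-\eta k}$. Use it to define groups and bands. Each value in an exceptional run is a group by itself, with its recorded letter as its band. Every other run is a group whose band is the interval between its recorded letters.

The words containing $z(\pi(1))\cdots z(\pi(k))$ for some $z\in\mathcal Z$ form an upward closed set. If $B$ is large enough, Lemma 3 shows that $\Xi_{n_1}$ belongs to this set with probability at least $1/2$, where $n_1=\lfloor(c+\varepsilon)k^2\rfloor$. There are at most $n_1^m$ ways to cut this word between the blocks. Hence some lengths $w_i$ with sum $n_1$ give $\Phi_0(\mathcal Z)\ge\frac12n_1^{-m}$.

A uniform word of length $\lambda RQ$ contains every word of length $Q$ with probability at least $1-QRe^{-\lambda}\ge1/2$. So truncating each $w_i$ at $\lambda RQ$ leaves $\Phi_0(\mathcal Z)\ge2^{-m-1}n_1^{-m}\ge k^{-3m}$. ∎

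Fix such a frame for each $\pi$, and set
$$u=\lceil\varepsilon Qk\rceil,\qquad\ell_i=w_i+3u,\qquad\Lambda=2\lambda RQ,\qquad f=Q/\lambda^3,\qquad q=e^{-Q/\lambda^2}.$$
Then $\ell_i\le\Lambda$, and
$$k^{a(m+f)}\le q^{-1/2}\quad\text{for every fixed }a\text{ and all large }k.\tag{1}$$
Since $u^2/(8R\Lambda)\ge3Q/\lambda^2$, Lemma 3 shows that, for upward closed $\mathcal L$ and $n+u\le\Lambda$,
$$P(\Xi_n\in\mathcal L)\ge q^2\quad\text{implies}\quad P(\Xi_{n+u}\in\mathcal L)\ge1-q.\tag{2}$$

We will need to ignore certain parts of the host. Let $F$ be a set of values in block $i$, and let $t\in[k]$. Form $z^i_{F,t}$ from $z^i$ by adding $t$ to each letter and then replacing the letter for each $v\in F$ by $\lambda R$ *jokers*. In the relation $\preceq$, a joker matches any one letter.

**Lemma 9.** *Let $|F|\le2f$ and $Z\subset\mathcal Z$. For a word $x$, put $Z[x]=\{z\in Z:z^i_{F,t}\preceq x\}$. Each of the following events has probability at least $1-q$:*

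*(a) $\mathcal Z[\Xi_{\ell_i}]\ne\emptyset$;*

*(b) $\Phi_i(Z[\Xi_{\ell_i}])\ge\Phi_{i-1}(Z)-2q$.*

*Proof.* We first claim that, for any $Z'\subset\mathcal Z$,
$$P(z^i\preceq\Omega_i\text{ for some }z\in Z')\ge q\quad\text{implies}\quad P(Z'[\Xi_{w_i+2u}]\ne\emptyset)\ge1-q.\tag{3}$$
There are at most $k^{6f}$ choices for the positions in $\Omega_i$ that represent $F$. By (1), some fixed choice works with probability at least $q^2$. Insert $\lambda R$ independent letters after each of these positions. This produces a uniform word of length at most $w_i+2f\lambda R\le w_i+u$ that has room for the jokers. Now (2) proves (3).

Part (a) follows with $Z'=\mathcal Z$, because $\Phi_0(\mathcal Z)\ge q$.

For (b), condition on $\Omega_{i+1},\dots,\Omega_m$, and let $Z'$ consist of the $z\in Z$ with $z^j\preceq\Omega_j$ for all $j>i$. By (3), the second probability in (3) is always at least the first minus $q$. Averaging gives
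$$E\,\Phi_i(Z[\Xi_{w_i+2u}])\ge\Phi_{i-1}(Z)-q.$$
Since $0\le\Phi_i\le1$, the word $\Xi_{w_i+2u}$ lies with probability at least $q$ in the upward closed set $\{x:\Phi_i(Z[x])\ge\Phi_{i-1}(Z)-2q\}$. Apply (2) once more. ∎

A single failure probability $q$ is much too large for a union bound over $S_k$. We will multiply many of them.

A *test* consists of a deterministic interval $X$ of host positions, a deterministic set $Y$ of letters, and a set of accepted words of length $|X|$. The accepted set may depend on the host letters before $X$. For every such past, we require two things:

- a uniform word is accepted with probability at least $1-q$;
- an accepted word remains accepted when an occurrence of a letter outside $Y$ is changed to any other letter.

The test *fails* if the restriction of $\xi$ to $X$ is not accepted. Its *support* is $X\times Y$.

**Lemma 10.** *If $N$ tests have pairwise disjoint supports, they all fail with probability at most $q^N$.*

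*Proof.* For $r\ge\min X_j-1$, let $M^j_r$ be the conditional probability that test $j$ fails given $\xi_1,\dots,\xi_r$. For smaller $r$, put $M^j_r=q$. It suffices to show that $\prod_jM^j_r$ is a supermartingale.

If $r\notin X_j$, then $M^j_r\le M^j_{r-1}$. If $r\in X_j$, then, given the past, $M^j_r$ attains its maximum at every letter outside $Y_j$. So we can write $M^j_r=\beta_j(1-\alpha_j(\xi_r))$, where $\beta_j \geq 0$, $0\le\alpha_j\le1$, and $\alpha_j$ vanishes outside $Y_j$. The sets $Y_j$ with $r\in X_j$ are disjoint. Taking products over these $j$ and averaging over $\xi_r$, we get
$$E\prod_j(1-\alpha_j)=1-\sum_jE\alpha_j\le\prod_j(1-E\alpha_j).$$
Since $\beta_j(1-E\alpha_j)=M^j_{r-1}$, the lemma follows. ∎

If block $i$ is placed at position $x$ with shift $t$, its *slot* is $(x,x+\ell_i]$. Either part of Lemma 9 then gives a test with support
$$(x,x+\ell_i]\times\bigcup_{v\text{ in block }i,\ v\notin F}(I_v+t).\tag{4}$$
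In part (b), the set $Z$ may depend on the host before the slot. A support has at most $\Lambda$ positions and at most $B^2Q$ letters.

Say that a value $v$ of the block is *hit* by a set $\mathcal E$ if $(x,x+\ell_i]\times(I_v+t)$ meets $\mathcal E$. If $F$ includes all the hit values, then (4) is disjoint from $\mathcal E$.

## 5. Proof of Theorem 2

Tests of kind (b) coordinate all the blocks, and they depend on the whole of $\pi$. We will confine their failures to a small exceptional set. A few blocks may have to lie across that set. For those we use tests of kind (a), which depend on only one block and therefore fail in far fewer places. The use of vertical shifts to obtain repeated attempts comes from Cibulka and Kynčl (2017) and He and Kwan (2020).

Let $\mathcal H$ be the event that every $\lambda R$ consecutive letters of the host include the whole alphabet. Its complement has probability at most $k^3Re^{-\lambda}=o(1)$. On $\mathcal H$, a string of $\lambda R$ matched jokers can be replaced by any letter we wish.

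**First Step: Blocks in Isolation**

Call $(x,t)$ *defective* for block $i$ if its slot lies in the host and, for some $F$ with $|F|\le f$, the slot contains no word $z^i_{F,t}$ with $z\in\mathcal Z$.

**Lemma 11.** *With high probability, every block of every $\pi\in\mathcal P_k(C,c)$ has at most $\lambda^8\Lambda Q$ defective pairs.*

*Proof.* Defectiveness depends on the block only through its *type*: the number $\ell_i$ and the list of its values, together with the endpoints of their groups and bands. For each $Q$ there are $k^{O(Q)}\le e^{\lambda Q}$ types.

A given support hits a given value for at most $2\Lambda B^4Q$ pairs $(x,t)$. Hence a union of at most $\lambda^4$ supports hits more than $f$ values of the block for at most
$$(Q/f)\,\lambda^4\cdot2\Lambda B^4Q<\lambda^8\Lambda Q$$
pairs.

Suppose that $\mathcal H$ holds and that some type has more than $\lambda^8\Lambda Q$ defective pairs. We can then choose $\lambda^4$ failed tests of kind (a) with disjoint supports, as follows. At each stage, take a defective pair at which the earlier supports hit at most $f$ values. Add those values to a set $F$ that witnesses the defect. On $\mathcal H$, the test with this larger set still fails.

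By (1), for a given type there are at most $q^{-1/2}$ choices of $(x,t,F)$ with $|F|\le2f$. Lemma 10 bounds the probability in question by
$$\sum_{Q\in\mathcal Q}e^{\lambda Q}q^{\lambda^4/2}=\sum_{Q\in\mathcal Q}e^{\lambda Q-\lambda^2Q/2}=o(1).\qquad∎$$

On the event of Lemma 11, averaging over $t\in[k]$ gives, for each $\pi$, a shift $t$ with
$$\#\{(i,x):(x,t)\text{ is defective for block }i\}\le2\lambda^8\Lambda.\tag{5}$$

**Second Step: The Exceptional Set**

Fix $\pi$, $t$, and a union $\mathcal E$ of supports. A *layout* labels each block as *free*, *local*, or *tested*, and gives the blocks disjoint slots in the host, in their natural order. A free block has a slot of length $\Lambda$. Any other block $i$ has a slot of length $\ell_i$, and a joker set $F_i$ defined as follows.

- If block $i$ is tested, $F_i$ consists of its values that are hit by $\mathcal E$ or whose groups meet a local block.
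- If block $i$ is local, $F_i$ consists of its values whose groups meet another local block.

The layout is *valid for $\mathcal E$* if every such $F_i$ has at most $f$ elements.

For a valid layout, start with $Z_0=\mathcal Z$. If block $i$ is tested, let $Z_i$ be the set of $z\in Z_{i-1}$ for which $z^i_{F_i,t}$ occurs in its slot. Otherwise let $Z_i=Z_{i-1}$. For a tested block, the requirement
$$\Phi_i(Z_i)\ge\Phi_{i-1}(Z_{i-1})-2q\tag{6}$$
is a test of kind (b) whose support is disjoint from $\mathcal E$. For any other block, (6) holds automatically.

**Lemma 12.** *With high probability, for every $\pi\in\mathcal P_k(C,c)$ and $t\in[k]$ there is a union $\mathcal E$ of fewer than $N=m\lambda^3$ supports such that (6) holds for every block of every layout valid for $\mathcal E$.*

*Proof.* Start with $\mathcal E=\emptyset$. As long as some valid layout has a failed test, add the support of that test to $\mathcal E$. If this continues for $N$ steps, we obtain $N$ failed tests with disjoint supports.

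These tests are specified by $\pi$, $t$, and the layout and block chosen at each step. By (1), each step has at most $m(3k^3)^m\le q^{-1/2}$ choices. Apply Lemma 10 to each fixed sequence of choices. For given $\pi$ and $t$, the probability of $N$ steps is at most $q^{N/2}\le e^{-\lambda k/2}$. Finally, $k\cdot k!\,e^{-\lambda k/2}\to0$. ∎

**Third Step: Construction of a Layout**

The next lemma concerns a fixed host. The randomness in its proof is auxiliary.

**Lemma 13.** *If $t$ satisfies (5) and $\mathcal E$ is a union of at most $m\lambda^3$ supports, then there is a layout valid for $\mathcal E$ in which no local block is placed at a defective pair.*

*Proof.* Call a value $v$ *heavy* if $I_v+t$ meets the letter sets of more than $\lambda^8$ of the supports, and *light* otherwise. Each letter set meets $I_v+t$ for at most $B^3Q$ values, so there are $O(k/\lambda^5)$ heavy values. Declare free each block with more than $f/3$ heavy values. There are $O(m/\lambda^2)$ such blocks, and their slots have total length $o(k^2)$. Put $\ell_i'=\Lambda$ for these blocks and $\ell_i'=\ell_i$ for the others.

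For $H\ge\Lambda$, let $A_i(H)$ be the set of integers $x$ such that $(x,x+H]\times(I_v+t)$ meets $\mathcal E$ for more than $f/3$ light values $v$ of block $i$. For one light value, the relevant $x$ lie in at most $\lambda^8$ intervals of length $2H$. Hence, for any arithmetic progression $\mathcal A$ with difference $1\le d\le m$,
$$|A_i(H)\cap\mathcal A|\le\frac{Q\lambda^8(3H/d)}{f/3}=\frac{9\lambda^{11}H}{d}.\tag{7}$$

Choose $\alpha$ uniformly in $[\lceil\varepsilon k^2\rceil]$ and, independently, $\theta$ uniformly in $[u]$. Give the blocks the provisional positions
$$x_i=\alpha+i\theta+\sum_{j<i}(\ell_j'+u).$$
Declare block $i$ local if it is not already free and $x_i\in A_i(\Lambda)$.

Call $j\ne i$ a *partner* of $i$ if more than $f/(3\lambda^{13})$ values of block $j$ lie in groups that meet block $i$. Each $i$ has at most $3B\lambda^{16}$ partners, and they all satisfy $|j-i|\ge D$.

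Set $H=\lambda^{30}\Lambda$. We claim that the following hold with probability $1-o(1)$.

1. No $(x_i,t)$ is defective for block $i$.
2. There are at most $\lambda^{13}$ local blocks.
3. If $j$ is a partner of a local block and $j\le j'\le \min(m, j+\lambda^{31})$, then $x_{j'}\notin A_{j'}(H)$.

By (5), the first assertion fails with probability $O(\lambda^8\Lambda/k^2)=o(1)$. By (7), a given block is local with probability $O(\lambda^{12}/m)$, so Markov's inequality gives the second.

For the third, consider a block $i$, a partner $j$, and an index $j'$ in the stated range. There are $O(m\lambda^{47})$ such triples, and each has $|j'-i|\ge D/2$. The pair $(x_i,\theta)$ determines $\alpha$. When $x_i$ is fixed and $\theta$ varies, $x_{j'}$ runs through a progression with difference $|j'-i|$. Two applications of (7) give
$$P\big(x_i\in A_i(\Lambda),\ x_{j'}\in A_{j'}(H)\big)\le\frac{9\lambda^{11}\Lambda}{\varepsilon k^2}\cdot\frac{18\lambda^{11}H}{Du}=O\Big(\frac{\lambda^{54}}{mD}\Big).$$
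The sum over the triples is $O(\lambda^{101}/D)=o(1)$. This proves the claim.

Fix $\alpha$ and $\theta$ for which all three assertions hold. Declare free every partner of a local block; by the third assertion, none of these is itself local. Declare the remaining unlabeled blocks tested. Enlarge the slots of the new free blocks to length $\Lambda$, and push later slots to the right just enough to keep the slots disjoint.

There are $O(\lambda^{29})$ enlargements, so every displacement is $O(\lambda^{29}\Lambda)$. Each provisional gap absorbs at least $u$ of the displacement, and $\Lambda/u=O(\lambda)$. A displaced block $j'$ therefore follows a partner of a local block by at most $\lambda^{31}$ places, and its slot stays inside $(x_{j'},x_{j'}+H]$. By the third assertion, $x_{j'}\notin A_{j'}(H)$. Since $A_{j'}(\Lambda)\subset A_{j'}(H)$, no local block is displaced. So no local block is at a defective pair.

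Every tested block, displaced or not, has at most $f/3$ light values that are hit, and it has at most $f/3$ heavy values. A tested or local block is not a partner of any local block. So at most $f/3$ of its values lie in groups that meet a local block other than itself. Thus $|F_i|\le f$ in all cases.

Finally, the last slot ends by position
$$\lceil\varepsilon k^2\rceil+\sum_iw_i+5mu+o(k^2)\le(c+7\varepsilon+o(1))k^2,$$
so the layout fits in the host. ∎

**Completion of Proof of Theorem 2**

Suppose that $\mathcal H$ and the events of Lemmas 11 and 12 hold, and let $\pi\in\mathcal P_k(C,c)$. Choose $t$ as in (5), then $\mathcal E$ as in Lemma 12, and then a layout as in Lemma 13. By (6), Lemma 8, and (1),
$$\Phi_m(Z_m)\ge k^{-3m}-2mq>0.$$
So there is a $z\in Z_m$. For each local block $i$ there is also a $\zeta_i\in\mathcal Z$ such that $(\zeta_i)^i_{F_i,t}$ occurs in its slot.

Define $\tilde z\in\mathcal Z$ one group at a time. If a group meets exactly one local block $i$, use $\zeta_i$ on it. On every other group, use $z$.

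By the definition of the joker sets, $\tilde z$ agrees with $z$ on the values of a tested block $i$ that lie outside $F_i$. It agrees with $\zeta_i$ on the values of a local block $i$ that lie outside $F_i$. Hence each of these slots contains $\tilde z^i_{F_i,t}$. The slot of a free block has room for $\lambda R$ jokers for each of its values.

On $\mathcal H$, we may replace every string of jokers by the required letter $\tilde z(v)+t$. The host therefore contains the subsequence
$$\tilde z(\pi(1))+t,\ \dots,\ \tilde z(\pi(k))+t,$$
which is a copy of $\pi$. This proves Theorem 2, and with it Theorem 1. ∎

## 6. Further Consequences and Open Problems

Let $n(\pi)$ be the least $n$ for which $\sigma_n$ contains $\pi$ with probability at least $1/2$. Below the threshold we exhibited a single missing pattern, so Theorem 1 gives
$$\lim_{k\to\infty}k^{-2}\max_{\pi\in S_k}n(\pi)=c_*.$$
It also shows that three statements are equivalent:

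- Alon's conjecture;
- its apparently weaker version for one pattern at a time (He and Kwan, 2020, Conjecture 5.3);
- the inequality $\gamma(\rho)\ge2$ for every fixed $\rho$.

Any selection rule for individual patterns now yields a bound for universality. Let $\beta(\pi)$ be the least expected number of independent uniform observations needed to select a copy of $\pi$ sequentially. Altschuler et al. (2026) prove that $k^{-2}\max_{\pi\in S_k}\beta(\pi)$ converges to a limit $c_+\le0.50568$. Apply this to $\rho^{\oplus N}$, of length $k$. For any $c>c_+$, Markov's inequality shows that $\sigma_{\lfloor ck^2\rfloor}$ contains this pattern with probability bounded away from zero, and so $\gamma(\rho)\sqrt c\ge1$. Therefore
$$1/4\le c_*\le0.50568,\qquad 1.406\le\gamma_*\le2.$$

The argument identifies $\gamma_*$ as an infimum, but it does not evaluate it. The first open problem is to find its value, and to decide whether any finite pattern attains it.

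The second concerns the next term in the asymptotics of $U_n$. For the increasing pattern, the correction has order $n^{1/6}$ with full information (Baik, Deift and Johansson, 1999) and order $\log n$ under sequential selection (Peng and Steele, 2016). The choice of scales in Lemmas 6 and 8 is much too coarse to reveal the order of $E U_n-\gamma_*\sqrt n$.
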